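\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\spn}{span}

\title{Point-hyperplane incidences, evasive sets, and rich flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the maximum number of incidences between $n$ points and $m$ hyperplanes in $\R^d$ whose incidence graph contains no $K_{s,s}$, where $s$ is a large constant. We improve the exponent in the lower bound of Sudakov and Tomon for every $d\geq 4$. We also show that the upper bound $O((mn)^{d/(d+1)}+m+n)$ of Chazelle, Brass and Knauer, and Apfelbaum and Sharir can be improved by a polynomial factor for every $d\geq 3$. For $m=n$, our upper bound is $O(n^{25/17})$ in $\R^3$. In high dimensions the exponent drops from $2-(2+o(1))/d$ to $2-(3.146\ldots+o(1))/d$, while the constructions give $2-(4+o(1))/d$.

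Our bounds match when $m\geq n^{d-1-1/(2d-2)}$. In particular, the answer in $\R^3$ is $\Theta(n^{3/5}m^{4/5}+m)$ for $m\geq n^{7/4}$. For all $m$ and $n$, we prove that our lower bound is optimal in a natural class of lattice constructions.
\end{abstract}

\section{Introduction}

A \emph{configuration} in $\R^d$ is a pair $(P,\cH)$, where $P$ is a finite set of points and $\cH$ is a finite set of hyperplanes. It is \emph{$K_{s,s}$-free} if no $s$ members of $\cH$ have $s$ points of $P$ in common. We write $I(P,\cH)$ for the number of \emph{incidences}, that is, pairs $(p,H)\in P\times\cH$ with $p\in H$. Let $f(d,n,m,s)$ be the maximum of $I(P,\cH)$ over $K_{s,s}$-free configurations of $n$ points and $m$ hyperplanes in $\R^d$. Throughout, $d,s\geq 2$ are fixed, and implied constants may depend on them.

In the plane, the Szemer\'edi--Trotter theorem \cite{SzT} gives $f(2,n,m,s)=\Theta((mn)^{2/3}+m+n)$. In higher dimensions, building on work of Chazelle \cite{Ch} and of Brass and Knauer \cite{BK}, Apfelbaum and Sharir \cite{AS} proved that
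\begin{equation}\label{eq:oldupper}
f(d,n,m,s)=O\big((mn)^{\frac{d}{d+1}}+m+n\big).
\end{equation}
To our knowledge, this has not been improved for any $d\geq 3$; see \cite{MST} for a recent account.

Lower bounds come from \emph{evasive sets}, which are large subsets of a grid with only a bounded number of points in each subspace of a given dimension. This connection was found by Brass and Knauer \cite{BK} and developed by Balko, Cibulka, and Valtr \cite{BCV}. Sudakov and Tomon \cite{ST} obtained evasive subsets of the grid of optimal order, and deduced \cite[Theorem 1.7]{ST} that if $s$ is large in terms of $d$, then
\begin{equation}\label{eq:oldlower}
f(d,n,m,s)=\begin{cases}
\Omega\big((mn)^{1-\frac{2d+3}{(d+2)(d+3)}}\big)&\text{for odd }d,\\[2pt]
\Omega\big((mn)^{1-\frac{2d^2+d-2}{(d+2)(d^2+2d-2)}}\big)&\text{for even }d.
\end{cases}
\end{equation}
In this paper we improve both (\ref{eq:oldupper}) and (\ref{eq:oldlower}).

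\subsection{Lower bounds}

For integers $a,b\geq 2$, let
$$\Phi_{a,b}(n,m)=n^{\frac{b(a-1)}{ab-1}}m^{\frac{a(b-1)}{ab-1}}.$$
Up to an $\varepsilon$ in the exponent, this is the main term in the upper bound of Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ} for $K_{s,s}$-free semialgebraic graphs with vertex classes in $\R^a$ and $\R^b$. The main term of (\ref{eq:oldupper}) is $\Phi_{d,d}$. We show that $\Phi_{a,b}$ is attained by points and hyperplanes in $\R^{a+b-2}$.

\begin{theorem}\label{thm:lower}
Let $a,b\geq 2$ be integers with $a+b=d+2$, and let $s\geq d+1$. Then for all $n$ and $m$,
$$f(d,n,m,s)=\Omega\big(\Phi_{a,b}(n,m)+m+n\big).$$
\end{theorem}

Choose $a$ and $b$ as equal as possible, and take the geometric mean of $\Phi_{a,b}$ and $\Phi_{b,a}$. This gives
$$f(d,n,m,s)=\begin{cases}
\Omega\big((mn)^{1-\frac{2d}{d^2+4d-1}}\big)&\text{for odd }d,\\[2pt]
\Omega\big((mn)^{1-\frac{2}{d+4}}\big)&\text{for even }d.
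\end{cases}$$
The exponent equals the one in (\ref{eq:oldlower}) for $d\leq 3$, and is strictly larger for every $d\geq 4$. The extreme cases $a=2$ and $b=2$ of Theorem \ref{thm:lower} were essentially known: they appear in \cite{BCV} with an $\varepsilon$ loss in the exponents. See also Sheffer \cite{Sh} for an earlier unbalanced construction. Our construction inserts two affine evasive sets into the planar example of Elekes \cite{El}.

\subsection{Upper bounds}

The problem is only interesting for $n^{1/d}\leq m\leq n^d$, as otherwise (\ref{eq:oldupper}) is linear. In this range we obtain a polynomial saving in every dimension above two.

\begin{theorem}\label{thm:upper}
Let $d\geq 3$ and $n^{1/d}\leq m\leq n^d$. Then
$$f(d,n,m,s)=O\bigg(n\Big(\frac{m^d}{n}\Big)^{\kappa}+m\Big(\frac{n^d}{m}\Big)^{\kappa'}\bigg),\quad\text{where}\quad \kappa=\frac{(d-1)^2}{d^3-d^2-1},\quad \kappa'=\frac{d-2}{d^2-d-1}.$$
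\end{theorem}

If $\kappa$ and $\kappa'$ are replaced with $\frac1{d+1}$, then both terms become $(mn)^{d/(d+1)}$. Since $\kappa'<\kappa<\frac1{d+1}$, the bound (\ref{eq:oldupper}) is not sharp for any $d\geq 3$ and $m=n^{\tau}$ with $1/d<\tau<d$. For example, $n$ points and $n$ planes in $\R^3$ with no $K_{s,s}$ have $O(n^{25/17})$ incidences, where (\ref{eq:oldupper}) gives $O(n^{3/2})$. This is a feature of real space: Milojevi\'c, Sudakov, and Tomon \cite{MST} showed that $n^{3/2}$ is attained over suitable finite fields.

For $m=n$ and large $d$, the exponents in (\ref{eq:oldupper}) and (\ref{eq:oldlower}) are about $2-2/d$ and $2-4/d$. Theorems \ref{thm:lower} and \ref{thm:upper} only affect lower order terms here. Our next result closes more than half of this gap.

\begin{theorem}\label{thm:large}
Let $\gamma=3.146\ldots$ be the solution of $\gamma-\ln\gamma=2$ with $\gamma>1$. There is an absolute constant $C$ such that
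$$f(d,n,n,s)=O\big(n^{2-\gamma/d+C/d^{3/2}}\big).$$
\end{theorem}

The proof finds a flat containing unusually many points, restricts the configuration to this flat, and repeats. Each step is more efficient than the last, because the dimension has dropped. This is similar in spirit to the recursion used by Zakharov \cite{Za} for Heilbronn's triangle problem in high dimensions. The argument also gives explicit exponents, which beat Theorem \ref{thm:upper} already for $d=5$. The table lists the exponents of $n$ in the bounds on $f(d,n,n,s)$.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c}
$d$ & lower bound (\ref{eq:oldlower}) & new lower bound & new upper bound & upper bound (\ref{eq:oldupper})\\ \hline
3 & $1.4$ & $7/5=1.4$ & $25/17\approx 1.471$ & $1.5$\\
4 & $\approx 1.485$ & $3/2=1.5$ & $74/47\approx 1.574$ & $1.6$\\
5 & $\approx 1.536$ & $17/11\approx 1.545$ & $41/25=1.64$ & $\approx 1.667$\\
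6 & $\approx 1.587$ & $8/5=1.6$ & $37/22\approx 1.682$ & $\approx 1.714$
\end{tabular}
\end{center}

\subsection{Sharp bounds}

When $m$ is large compared to $n$, we determine the order of magnitude of $f$. By duality, the same holds with the roles of $m$ and $n$ exchanged.

\begin{theorem}\label{thm:sharp}
Let $s\geq d+1$ and $m\geq n^{d-1-\frac{1}{2d-2}}$. Then
$$f(d,n,m,s)=\Theta\big(n^{\frac{d}{2d-1}}m^{\frac{2d-2}{2d-1}}+m\big).$$
\end{theorem}

This appears to be the first sharp superlinear bound on $f$ for $d\geq 3$ and large $s$. Nearly sharp bounds of this form were known under the much stronger assumption that any \emph{two} hyperplanes share a bounded number of points \cite{FPSSZ,Sh}. We believe that Theorem \ref{thm:lower} gives the truth in the entire range.

\begin{conjecture}\label{conj}
For all $n$ and $m$, we have $f(d,n,m,s)=O\big(m+n+\max_{a+b=d+2}\Phi_{a,b}(n,m)\big)$.
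\end{conjecture}

We are not able to prove this, and the case $m=n$ remains open for every $d\geq 3$. However, we can show that lattice constructions of the usual kind give no counterexample. Say that a configuration has \emph{height at most $M$} if its points $p$ and hyperplanes $H$ have homogeneous coordinate vectors $x_p,y_H\in\Z^{d+1}\setminus\{0\}$ with $|\langle x_p,y_H\rangle|\leq M$ for all $p$ and $H$. Incidences are then the pairs with scalar product zero. If zero is not much more popular than the average value, there are $O(nm/M)$ of them. This is the case for the constructions in \cite{BCV,BK,ST}, and for ours.

\begin{theorem}\label{thm:lattice}
Let $M\geq 1$, and let $(P,\cH)$ be a $K_{s,s}$-free configuration in $\R^d$ of height at most $M$, with $|P|\leq n$ and $|\cH|\leq m$. Then
$$I(P,\cH)=O\bigg(m+n+\sum_{\alpha=1}^{d-1}\big(n^{\alpha}m^{d-\alpha}M^{\alpha(d-\alpha)}\big)^{1/d}\bigg).$$
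In particular, if $I(P,\cH)=O(nm/M)$, then $I(P,\cH)$ satisfies the bound in Conjecture \ref{conj}.
\end{theorem}

\medskip

Section \ref{sect:lower} contains the construction for Theorem \ref{thm:lower}. In Section \ref{sect:upper} we establish our key lemma and deduce Theorems \ref{thm:upper} and \ref{thm:sharp}. We iterate this lemma in Section \ref{sect:large} to obtain Theorem \ref{thm:large}. Theorem \ref{thm:lattice} is proved in Section \ref{sect:lattice}.

\section{Constructions from evasive sets}\label{sect:lower}

This section is devoted to Theorem \ref{thm:lower}. A \emph{$k$-flat} is a $k$-dimensional affine subspace, and $[A]=\{1,\dots,A\}$. We use the following result of Ghosal, Goenka, and Keevash \cite[Theorem 1.1]{GGK}, in which the case $k=0$ is trivial.

\begin{lemma}[\cite{GGK}]\label{lemma:evasive}
Let $0\leq k<r$ be integers. For every positive integer $A$, there is a subset of $[A]^r$ of size $\Omega_r(A^{r-k})$ which has no $r+2$ points in a $k$-flat.
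\end{lemma}

With a larger constant in place of $r+2$, this is \cite[Theorem 1.4]{ST}, and that version suffices if one only wants Theorem \ref{thm:lower} for large $s$. After deleting points, we may assume that the set has at most $A^{r-k}$ elements.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We can always add points and hyperplanes that take part in no incidences, so it is enough to use at most $n$ points and at most $m$ hyperplanes. One point on $m$ hyperplanes, or $n$ points on one hyperplane, shows that $f(d,n,m,s)\geq\max\{m,n\}$.

Let $u=(n^b/m)^{1/(ab-1)}$ and $v=(m^a/n)^{1/(ab-1)}$, so that
$$n=u^av,\qquad m=uv^b,\qquad \Phi_{a,b}(n,m)=u^av^b=mu^{a-1}=nv^{b-1}.$$
If $u<d$ or $v<1$, then $\Phi_{a,b}(n,m)=O(m+n)$ and we are done. Otherwise, let $A=\lfloor u/d\rfloor$ and $B=\lfloor v\rfloor$. Lemma \ref{lemma:evasive} with $r=d-1$ provides
\begin{itemize}
\item $X\subset[A]^{d-1}$ with $\Omega(A^{a-1})\leq |X|\leq A^{a-1}$ and no $d+1$ points in a $(b-2)$-flat,
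\item $Y\subset[B]^{d-1}$ with $\Omega(B^{b-1})\leq |Y|\leq B^{b-1}$ and no $d+1$ points in an $(a-2)$-flat.
\end{itemize}
Let $P=X\times[dAB]$, and let $\cH$ consist of the hyperplanes
$$H_{y,z}=\{(x,w)\in\R^{d-1}\times\R: w=\langle x,y\rangle+z\},\qquad y\in Y,\ z\in[AB].$$
Then $|P|\leq dA^aB\leq n$ and $|\cH|\leq AB^b\leq m$. As $\langle x,y\rangle+z\in[dAB]$ for every $x\in X$, each hyperplane contains exactly $|X|$ points of $P$. Hence $I(P,\cH)=|X||Y|AB=\Omega(u^av^b)$.

Suppose that $d+1$ distinct points $(x_i,w_i)\in P$ all lie on $d+1$ distinct hyperplanes $H_{y_j,z_j}\in\cH$. Then $w_i-z_j=\langle x_i,y_j\rangle$ for all $i,j$. In particular, $x_i$ determines $w_i$, so the $x_i$ are distinct, and likewise the $y_j$ are distinct. By the choice of $X$ and $Y$, the vectors $x_i-x_1$ span a space of dimension at least $b-1$, and the vectors $y_j-y_1$ span a space of dimension at least $a-1$. These two subspaces of $\R^{d-1}$ are orthogonal, since
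$$\langle x_i-x_1,y_j-y_1\rangle=(w_i-z_j)-(w_i-z_1)-(w_1-z_j)+(w_1-z_1)=0.$$
This is impossible, because $(a-1)+(b-1)=d$.
\end{proof}

For $d=4$ and $a=b=3$, one can instead take $X$ and $Y$ with no three collinear points, by a result of P\'or and Wood \cite{PW}. This gives $n$ points and $n$ hyperplanes in $\R^4$ with $\Omega(n^{3/2})$ incidences and no $K_{3,3}$.

\section{Upper bounds via rich flats}\label{sect:upper}

Here we prove Theorems \ref{thm:upper} and \ref{thm:sharp}. Our only geometric tool is the partition theorem of Matou\v{s}ek \cite{Ma}. Say that a hyperplane \emph{splits} a set if it contains some, but not all, of its points.

\begin{lemma}[\cite{Ma}]\label{lemma:partition}
Let $P$ be a set of $n$ points in $\R^d$, and let $2\leq k\leq n$ be an integer. Then $P$ can be partitioned into classes of size at least $k$ and less than $2k$ such that every hyperplane splits $O((n/k)^{1-1/d})$ classes.
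\end{lemma}

In \cite{Ma}, each class is enclosed in a relatively open simplex, and the bound is on the number of simplices that a hyperplane meets but does not contain. This implies the form above.

We also need the dual statement. Given $m$ hyperplanes, choose coordinates in which none of them is vertical, and represent the hyperplane $w=\langle x,y\rangle+z$ by the point $(y,z)$. The hyperplanes through a given point are then represented by the points of a hyperplane. Hence, for $2\leq k\leq m$, we can partition the $m$ hyperplanes into classes of size in $[k,2k)$ such that for every point $p$, only $O((m/k)^{1-1/d})$ classes have both a member containing $p$ and a member avoiding $p$.

Given a $K_{s,s}$-free configuration $(P,\cH)$, call a flat \emph{rich} if it contains at least $s$ points of $P$. We use the forbidden subgraph through the following observation:
\begin{equation}\label{eq:rich}
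\text{every rich flat is contained in fewer than $s$ members of $\cH$.}
\end{equation}
Our key lemma trades incidences with $\cH$ for incidences with a small family of rich flats. For a family of flats $\cF$, we define $I(P,\cF)$ in the same way as for hyperplanes.

\begin{lemma}\label{lemma:key}
Let $a\in[d]$, let $t\geq 1$ be real, and let $(P,\cH)$ be a $K_{s,s}$-free configuration in $\R^d$ with $|P|=n$ and $|\cH|\leq m$. Then there is a family $\cF$ of $O(mt^{a-1})$ rich $(d-a)$-flats, each an intersection of members of $\cH$, such that
$$I(P,\cH)=O\big(n(m/t)^{1-1/d}+n+mt^{a-1}+I(P,\cF)\big).$$
\end{lemma}

\begin{proof}
We may assume that $|\cH|=m\geq s$. Partition $\cH$ using the dual form of Lemma \ref{lemma:partition} with $k=\min\{\lceil st\rceil,m\}$. Every class has at least $s$ and at most $O(t)$ members. Call a sequence of at most $a$ hyperplanes \emph{local} if it is nonempty and its members belong to the same class. There are $O(mt^{a-1})$ local sequences. Let $\cF$ be the family of rich $(d-a)$-flats that are intersections of local sequences.

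For a class $\cC$ and $p\in P$, let $\cC_p$ be the set of members of $\cC$ containing $p$. If $0<|\cC_p|<s$, then $\cC$ also has a member avoiding $p$. Therefore, the pairs $(p,\cC)$ with $|\cC_p|<s$ account for $O(n(m/k)^{1-1/d})=O(n(m/t)^{1-1/d}+n)$ incidences.

Now consider an incidence $(p,H)$ with $H\in\cC$ and $|\cC_p|\geq s$. Start with $H_1=H$. As long as we have fewer than $a$ hyperplanes and some member of $\cC_p$ does not contain their intersection, append such a member. We end with a local sequence $H_1,\dots,H_j$, whose intersection $F$ contains $p$ and has dimension $d-j$.

If $F$ is not rich, then the sequence determines $H$ and leaves fewer than $s$ choices for $p$. So this happens for $O(mt^{a-1})$ incidences. If $F$ is rich, then by (\ref{eq:rich}) some member of $\cC_p$ does not contain $F$. Hence $j=a$ and $F\in\cF$. By (\ref{eq:rich}) again, the pair $(p,F)$ leaves fewer than $s$ choices for $H$, so this happens for at most $sI(P,\cF)$ incidences.
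\end{proof}

The simplest way to use the lemma is to count rich flats through the points that they contain.

\begin{corollary}\label{cor:unbalanced}
For every integer $2\leq a\leq d$,
$$f(d,n,m,s)=O\big(\Phi_{a,d}(n,m)+n^{d-a+1}+m\big).$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{lemma:key} with $t=\max\{1,(n^d/m)^{1/(ad-1)}\}$. Then
$$n(m/t)^{1-1/d}\leq mt^{a-1}=\max\{m,\Phi_{a,d}(n,m)\},$$
so it remains to show that $I(P,\cF)=O(n^{d-a+1})$. Let $F\in\cF$ and $p\in P\cap F$. The affine hull $G$ of $P\cap F$ is spanned by $p$ and $d-a$ further points of $P$, with repetitions allowed. Thus there are at most $n^{d-a+1}$ possibilities for the pair $(p,G)$. The flat $G$ is rich, so fewer than $s$ members of $\cH$ contain it, and $F$ is the intersection of some of these. Hence $I(P,\cF)\leq 2^sn^{d-a+1}$.
\end{proof}

The case $a=d$ recovers (\ref{eq:oldupper}). The case $a=2$ gives our sharp bound.

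\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The lower bound is Theorem \ref{thm:lower} with $a=2$ and $b=d$. The assumption on $m$ says that $m^{2d-2}\geq n^{2d^2-4d+1}$, which is equivalent to $\Phi_{2,d}(n,m)\geq n^{d-1}$. So the upper bound follows from Corollary \ref{cor:unbalanced} with $a=2$.
\end{proof}

For Theorem \ref{thm:upper}, we first divide the configuration into unbalanced pieces, and then use the case $a=d-1$ on each piece.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Write $\Phi=\Phi_{d-1,d}$, that is, $\Phi(x,y)=(x^{d(d-2)}y^{(d-1)^2})^{1/(d^2-d-1)}$. For all $n'$ and $m'$, Corollary \ref{cor:unbalanced} gives
\begin{equation}\label{eq:piece}
f(d,n',m',s)=O\big(\Phi(n',m')+n'^2+m'\big).
\end{equation}
Note that $\Phi(n,m)=m(n^d/m)^{\kappa'}\geq m$. Let $t=(m^d/n)^{\kappa}\geq 1$, so our goal is the bound $O(nt+\Phi(n,m))$. If $st>n$, then $n^2=O(nt)$, and (\ref{eq:piece}) with $(n',m')=(n,m)$ suffices.

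Otherwise, let $(P,\cH)$ be a $K_{s,s}$-free configuration of $n$ points and $m$ hyperplanes, and apply Lemma \ref{lemma:partition} to $P$ with $k=\lceil st\rceil$. We get $\Theta(n/t)$ classes $P_i$, each of size $\Theta(t)$ and at least $s$. Each class is entirely contained in fewer than $s$ members of $\cH$, and such containments give $O(n)$ incidences in total. Let $m_i$ be the number of members of $\cH$ that split $P_i$. Then $\sum_i m_i=O(m(n/t)^{1-1/d})$, so the average of the $m_i$ is $O(\mu)$, where
$$\mu=m(t/n)^{1/d}=t^{(1+1/\kappa)/d}=t^{\frac{d^2-2}{(d-1)^2}}.$$
We have $\mu\leq t^2$ and $\Phi(t,\mu)=t^2$. As $\Phi$ is concave in its second variable, (\ref{eq:piece}) yields
$$I(P,\cH)=O\Big(n+\sum_i\big(\Phi(t,m_i)+t^2+m_i\big)\Big)=O\Big(n+\frac nt\big(\Phi(t,\mu)+t^2+\mu\big)\Big)=O(nt).\qedhere$$
\end{proof}

\section{Upper bounds in high dimensions}\label{sect:large}

We now turn to Theorem \ref{thm:large}. This time we estimate $I(P,\cF)$ in Lemma \ref{lemma:key} by bounding the number of points in each $F\in\cF$. The hyperplanes cut out a lower dimensional configuration on $F$, to which the lemma can be applied again.

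\begin{lemma}\label{lemma:iteration}
Let $d=d_0>d_1>\dots>d_\ell=0$ be integers with $d_{\ell-1}\geq 2$. Let $m\geq\delta$, where $\delta$ is sufficiently large in terms of $d$ and $s$, and set $t_j=\max\{1,m\delta^{-d_j/(d_j-1)}\}$ for $0\leq j<\ell$. Let $(P,\cH)$ be a $K_{s,s}$-free configuration in $\R^d$ with $|\cH|\leq m$, in which every point lies on at least $\delta$ hyperplanes. Then
$$I(P,\cH)=O\bigg(\delta\prod_{j=0}^{\ell-1}\frac m\delta\, t_j^{\,d_j-d_{j+1}-1}\bigg).$$
\end{lemma}

\begin{proof}
We use induction on $\ell$. Apply Lemma \ref{lemma:key} with $a=d-d_1$ and $t=Kt_0$, where $K=K(d,s)$ is a large constant. We have $(m/t)^{1-1/d}\leq\delta/\sqrt K$ and $|P|\leq I(P,\cH)/\delta$. So if $K$ and $\delta$ are large, the first two terms in Lemma \ref{lemma:key} contribute at most $I(P,\cH)/2$. This leaves
$$I(P,\cH)=O\big(mt_0^{a-1}+I(P,\cF)\big),\qquad\text{where }|\cF|=O(mt_0^{a-1}).$$
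If $\ell=1$, then $\cF$ is empty, as a $0$-flat is never rich, and we are done. Let $\ell\geq 2$, and write
$$W=\prod_{j=1}^{\ell-1}\frac m\delta\, t_j^{\,d_j-d_{j+1}-1}\geq\frac m\delta\geq 1.$$
It is enough to prove that $|P\cap F|=O(W)$ for every $F\in\cF$.

If $H\in\cH$ meets $F$ but does not contain it, then $H\cap F$ is a hyperplane of $F$, which we call the \emph{trace} of $H$. A trace is \emph{heavy} if it comes from at least $s$ members of $\cH$, and \emph{light} otherwise. By (\ref{eq:rich}), a heavy trace is not rich. Hence the hyperplanes with heavy traces have at most $sm$ incidences with $P\cap F$, and at most $4sm/\delta=O(W)$ points of $P\cap F$ lie on more than $\delta/4$ such hyperplanes.

Let $P'$ be the set of the remaining points of $P\cap F$. As $F$ is rich, fewer than $s$ members of $\cH$ contain it. So each point of $P'$ lies on at least $3\delta/4-s\geq\delta/2$ hyperplanes with light traces, and thus on at least $\delta'=\delta/(2s)$ distinct light traces. The set $P'$ and the light traces form a $K_{s,s}$-free configuration in $F\cong\R^{d_1}$ with at least $\delta'|P'|$ incidences. Replacing $\delta$ by $\delta'$ changes $W$ by at most a constant factor, so the induction hypothesis bounds the number of these incidences by $O(\delta'W)$. Therefore $|P'|=O(W)$, as required.
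\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Fix $0<\theta<1$, let $m=n$ be large, and let $\delta=n^{1-\theta}$. The points lying on fewer than $\delta$ hyperplanes give at most $n^{2-\theta}$ incidences. We apply Lemma \ref{lemma:iteration} to the other points. Here $m/\delta=n^\theta$ and $t_j=n^{\varphi(d_j)}$, where
$$\varphi(k)=\max\Big\{0,\frac{k\theta-1}{k-1}\Big\}.$$
We conclude that $f(d,n,n,s)=O(n^{2-\theta})$ whenever some sequence as in the lemma satisfies
\begin{equation}\label{eq:criterion}
\ell\theta+\sum_{j=0}^{\ell-1}(d_j-d_{j+1}-1)\varphi(d_j)\leq 1.
\end{equation}

In the rest of the proof, implied constants are absolute. By increasing $C$, we may assume that $d$ is large. Let $\theta=c/d$ with $3\leq c\leq\gamma$, and choose the sequence so that all gaps $d_j-d_{j+1}$ are between $\sqrt d$ and $3\sqrt d$. Then $\ell\theta=O(d^{-1/2})$. Let $\psi(x)=\max\{0,\theta-1/x\}$ for $x>0$. We have $\varphi(k)=\frac{k}{k-1}\psi(k)$, and $\psi(k)=0$ unless $k>d/4$, so $\varphi(k)=\psi(k)+O(d^{-2})$. Since $\psi$ is nondecreasing with values in $[0,\theta]$,
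$$\sum_{j=0}^{\ell-1}(d_j-d_{j+1})\psi(d_j)\leq 3\sqrt d\,\theta+\int_{1/\theta}^{d}\Big(\theta-\frac1x\Big)\,dx=c-1-\ln c+O(d^{-1/2}).$$
Hence the left hand side of (\ref{eq:criterion}) is at most $c-1-\ln c+O(d^{-1/2})$. The function $c-1-\ln c$ equals $1$ at $c=\gamma$, and its derivative is at least $2/3$ on $[3,\gamma]$. So (\ref{eq:criterion}) holds for some $c=\gamma-O(d^{-1/2})$.
\end{proof}

The upper bounds for $d=5$ and $d=6$ in the table come from (\ref{eq:criterion}). It holds with equality for the sequence $(5,3,0)$ with $\theta=9/25$, and for $(6,3,0)$ with $\theta=7/22$.

\section{Optimality among lattice constructions}\label{sect:lattice}

It remains to prove Theorem \ref{thm:lattice}. The \emph{dual} $\Delta^*$ of a lattice $\Delta$ consists of the vectors in the span of $\Delta$ that have integer scalar product with every element of $\Delta$. If $e_1,\dots,e_r$ is a basis of $\Delta$, then $e_1^*,\dots,e_r^*$ denotes the dual basis of $\Delta^*$. We need two standard facts, see e.g.\ \cite{Ca}.
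\begin{itemize}
\item[(i)] If $z\in\Delta^*\setminus\{0\}$, then $\Delta\cap z^\perp$ has rank one less than $\Delta$, and its dual is the orthogonal projection of $\Delta^*$ to $z^\perp$.
\item[(ii)] Every lattice of rank $r$ has a basis with $|e_1|\leq\dots\leq|e_r|$ and $|e_i||e_i^*|=O_r(1)$ for all $i$.
\end{itemize}
For (ii), take a reduced basis, so that $\prod_j|e_j|=O_r(\det\Delta)$, and note that $|e_i^*|\leq\prod_{j\neq i}|e_j|/\det\Delta$.

We first count the subspaces that can be spanned by the short vectors of a hyperplane section of a lattice.

\begin{lemma}\label{lemma:subspaces}
Let $\Delta$ be a lattice of rank $d$, let $k\in[d-1]$, $\lambda,R>0$ and $K\geq 1$. Consider all $z\in\Delta^*$ with $0<|z|\leq R$, and all bases $g_1,\dots,g_{d-1}$ of $\Delta\cap z^\perp$ such that
$$|g_i|\leq K\lambda\ \text{ for }i\leq k,\qquad |g_i^*|\leq K/\lambda\ \text{ for }i>k.$$
The number of subspaces $E=\spn(g_1,\dots,g_k)$ obtained in this way is $O_{d,K}((1+\lambda R)^k)$.
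\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the sets of vectors of $\Delta$ of length at most $\lambda/(3K)$ and $dK\lambda$, respectively. We can cover $S'$ by $O_{d,K}(1)$ balls of radius $\lambda/(6K)$, and the lattice points in each such ball lie in a translate of $S$. So $|S'|=O_{d,K}(|S|)$.

Fix $z$, the basis, and $E$. The function $\langle\cdot,z\rangle$ takes at most $1+\lambda R$ values on $S$. Take its largest fiber, and subtract one element of this fiber from all of its elements. We get a set $U\subset\Delta\cap z^\perp$ of at least $|S|/(1+\lambda R)$ vectors, each of length at most $2\lambda/(3K)$. For $u\in U$ and $i>k$, the coefficient $\langle u,g_i^*\rangle$ of $g_i$ in $u$ is an integer of absolute value at most $2/3$. Thus $U\subset E$.

For $(u_1,\dots,u_k)\in U^k$, the determinant of $(u_1+jg_1,\dots,u_k+jg_k)$ with respect to $g_1,\dots,g_k$ is a monic polynomial of degree $k$ in $j$. So it is nonzero for some $j\in\{0,\dots,k\}$, and for this $j$ we get an ordered basis of $E$ consisting of vectors of $S'$. Each basis arises at most $k+1$ times. Hence at least $|U|^k/(k+1)$ elements of $(S')^k$ span $E$, and the number of possible $E$ is at most $(k+1)(1+\lambda R)^k|S'|^k/|S|^k$.
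\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $Q$ be the convex hull of the vectors $\pm x_p$ and a small ball around the origin, so that $|\langle v,y_H\rangle|\leq M$ for all $v\in Q$ and $H\in\cH$. By John's theorem, there is an invertible linear map $T$ such that $TQ$ lies between the origin-centered balls of radii $1/\sqrt{d+1}$ and $1$. We identify $p$ with the vector $x=Tx_p$, and $H$ with $y=(T^{-1})^{\top}y_H$. This preserves the scalar products. Writing $\Lambda=T\Z^{d+1}$ and $R=\sqrt{d+1}\,M$, all points $x$ and hyperplanes $y$ satisfy
$$x\in\Lambda,\quad |x|\leq 1,\qquad y\in\Lambda^*,\quad |y|\leq R.$$
At a cost of $O(m+n)$, we only count incidences $(x,y)$ in which $x$ lies on at least $s$ hyperplanes and $y$ contains at least $s$ points.

Fix such an incidence. Let $\Delta_x$ be the projection of $\Lambda$ to $x^\perp$, and let $\Delta_y$ be the projection of $\Lambda^*$ to $y^\perp$. By (i), these are lattices of rank $d$, with $y\in\Delta_x^*=\Lambda^*\cap x^\perp$ and $x\in\Delta_y^*=\Lambda\cap y^\perp$. By (i) again, the dual of $\Gamma=\Delta_x\cap y^\perp$ is the projection of $\Lambda^*\cap x^\perp$ to $y^\perp$. As $x\perp y$, this means that $\Gamma^*=\Delta_y\cap x^\perp$. Choose a basis $e_1,\dots,e_{d-1}$ of $\Gamma$ as in (ii), with $|e_i||e_i^*|\leq K$ for a constant $K=K(d)\geq 2$. For $0\leq i\leq d-1$, let
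$$L_i=\spn(x,e_1,\dots,e_i),\qquad\text{so that}\qquad L_i^\perp=\spn(y,e_{i+1}^*,\dots,e_{d-1}^*).$$
The space $L_0$ contains one point of $P$, while $L_{d-1}=y^\perp$ contains at least $s$. Let $\beta\in[d-1]$ be the first index for which $L_\beta$ contains at least $s$ points, and let $\alpha=d-\beta$. Then
\begin{equation}\label{eq:few}
|P\cap L_{\beta-1}|<s\qquad\text{and}\qquad|\cH\cap L_\beta^\perp|<s.
\end{equation}
Let $\lambda$ be the integer power of $2$ with $\lambda\leq|e_\beta|<2\lambda$, and call $(\beta,\lambda)$ the \emph{type} of the incidence. We have $|e_i|\leq 2\lambda$ for $i\leq\beta$, and $|e_i^*|\leq K/\lambda$ for $i\geq\beta$.

We claim that $1/(2R)\leq\lambda\leq K$. Every hyperplane $y'$ through $x$ belongs to $\Delta_x^*$. If $2\lambda R<1$, then for $i\leq\beta$ the integer $\langle e_i,y'\rangle$ must be zero, so $y'\in L_\beta^\perp$. As $x$ lies on at least $s$ hyperplanes, this contradicts (\ref{eq:few}). Similarly, every point $x'$ on $y$ belongs to $\Delta_y^*$. If $\lambda>K$, then $\langle x',e_i^*\rangle=0$ for $i\geq\beta$, so $x'\in L_{\beta-1}$. This also contradicts (\ref{eq:few}).

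Now we count the incidences of type $(\beta,\lambda)$ in two ways. Given $x$, apply Lemma \ref{lemma:subspaces} to $\Delta_x$ with $z=y$ and $k=\beta$. It leaves $O((1+\lambda R)^\beta)=O((\lambda M)^\beta)$ choices for $L_\beta$, and then (\ref{eq:few}) leaves fewer than $s$ choices for $y$. Given $y$, apply the lemma to $\Delta_y$ with $z=x$, $k=\alpha$ and the basis $e_{d-1}^*,\dots,e_1^*$, using $1/\lambda$ and $1$ in place of $\lambda$ and $R$. It leaves $O((1+1/\lambda)^\alpha)=O(\lambda^{-\alpha})$ choices for $L_{\beta-1}^\perp$, and then (\ref{eq:few}) leaves fewer than $s$ choices for $x$. So the number of incidences of type $(\beta,\lambda)$ is
$$O\big(\min\{n(\lambda M)^\beta,\ m\lambda^{-\alpha}\}\big).$$
As $\lambda$ runs over the powers of $2$, the first expression increases geometrically and the second decreases geometrically. The sum of the minima is therefore at most a constant times the value at which the two expressions agree, which is $(n^\alpha m^\beta M^{\alpha\beta})^{1/d}$. Summing over $\beta$ proves the first assertion.

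Finally, write $I=I(P,\cH)$ and suppose that $M=O(nm/I)$. Then either $I=O(m+n)$, or $I^d=O(n^\alpha m^\beta(nm/I)^{\alpha\beta})$ for some positive integers $\alpha,\beta$ with $\alpha+\beta=d$. Setting $a=\alpha+1$ and $b=\beta+1$, the latter reads $I^{ab-1}=O(n^{b(a-1)}m^{a(b-1)})$, that is, $I=O(\Phi_{a,b}(n,m))$.
\end{proof}

\end{document}
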